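\documentclass[11pt,letterpaper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[procnumbered,ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DontPrintSemicolon
\SetProcNameSty{textsc}

\newcommand{\eps}{\varepsilon}
\newcommand{\net}{\operatorname{net}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\inc}{\operatorname{in}}

\title{Decremental Single-Source Reachability in Residual Graphs\\
and Online Bipartite Matching in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When flow is sent from a source along one augmenting path after another, the set of nodes reachable in the residual graph only shrinks. Algorithms for decremental reachability still do not apply, because every augmentation reverses edges. We show that this set can be maintained deterministically in total time $m^{1+o(1)}$, plus $m^{o(1)}$ per request, when the endpoints and amounts of the augmentations are chosen online and new nodes arrive together with their incoming edges. Here $m$ is the number of edges, and capacities are polynomially bounded integers. For unit capacities we also output the augmenting paths, in expected total time $m^{1+o(1)}$ against an adaptive adversary.

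As a consequence, an \emph{exact} maximum matching of an $n$-node bipartite graph, one side of which arrives online, can be maintained in expected total time $m^{1+o(1)}$ with $O(n\log^2 n)$ expected changes to the matching. The previous time bound was $O(m\sqrt n)$ [Bosek et al., FOCS 2014]. We also solve the online monotone parametric minimum cut problem of Gallo, Grigoriadis, and Tarjan exactly in almost-linear time.
\end{abstract}

\section{Introduction}

This paper is about single-source reachability in the residual graph of a growing flow. We are given a directed graph $G$ with integer edge capacities and a source node $s$. Every other node $v$ has a \emph{demand} $d_v$, which is initially zero. Two kinds of operations are presented online.
\begin{itemize}
\item A \emph{request} $(v,k)$ asks for $k$ more units of flow from $s$ to $v$. The algorithm must return the largest $b\le k$ such that the demands can still be served after adding $b$ to $d_v$, and then $b$ is added. Earlier flow may be rerouted.
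\item An \emph{arrival} adds a new node together with its incoming edges.
\end{itemize}
After each operation the algorithm must know which nodes are reachable from $s$ in the residual graph, that is, which nodes could receive one more unit. This set does not depend on the flow that serves the demands, and a node that leaves it never returns. In this sense the problem is decremental. The residual graph itself is not decremental, since serving a unit reverses a path. We want to minimize the total time for all operations, in terms of the final numbers $n$ of nodes and $m$ of edges.

For unit capacities we also ask for the paths. The task is then: \emph{given $v$, find a path from $s$ to $v$ and reverse it, or report that there is none.} This is the inner loop of the Ford--Fulkerson method, with the endpoints chosen by an adversary.

\paragraph*{Related Work.}
For reachability under edge deletions, the $O(mn)$ total time of the Even--Shiloach tree~\cite{ES81} was first beaten by Henzinger, Krinninger, and Nanongkai~\cite{HKN14,HKN15}. The bound then dropped to $\tilde O(m\sqrt n)$~\cite{CHILP16} and to $\tilde O(m)$~\cite{BPW19} with randomization, and to $m^{1+o(1)}$ without it~\cite{BCKLMPS24}. Almost-linear time is now also known for approximate single-source shortest paths under insertions~\cite{Liu25} and under deletions~\cite{CLMW26}. A main motivation for this line of work is to find augmenting paths quickly. None of these data structures allows the path it has found to be reversed. Static algorithms can work around this by routing many paths in a batch (see, e.g.,~\cite{CK24}), which is not possible online.

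The best studied case of our problem is \emph{online bipartite matching with replacements}~\cite{GKKV95}. Clients arrive one at a time with their edges to servers, and a maximum matching has to be maintained. Bosek, Leniowski, Sankowski, and Zych~\cite{BLSZ14} achieved total time $O(m\sqrt n)$, the offline bound of Hopcroft and Karp, with $O(n\sqrt n)$ changes to the matching. Bernstein, Holm, and Rotenberg~\cite{BHR19} proved that shortest augmenting paths make only $O(n\log^2 n)$ changes, close to the lower bound of $\Omega(n\log n)$~\cite{GKKV95}. Their implementation takes time $O(m\sqrt{n\log n})$. The offline problem has since been solved in time $m^{1+o(1)}$~\cite{CKLPPS22}, but to our knowledge the online bound has not moved. With capacities, our problem contains the online monotone parametric minimum cut problem, which Gallo, Grigoriadis, and Tarjan~\cite{GGT89} solve in time $O(nm\log(n^2/m))$ for $O(n)$ parameter values.

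Dynamic interior point methods~\cite{BLS23,CKLMP24,BCKLMPS24} detect in almost-linear time the moment at which a flow value crosses one fixed threshold. They therefore maintain $(1-\eps)$-approximations in time $m^{1+o(1)}/\eps$, which is $m^{1+o(1)}n$ for exact matching. Under arbitrary edge insertions or deletions, this is essentially optimal if the OMv conjecture holds~\cite{HKNS15,Dah16}. The closest result to ours is the decremental algorithm of van den Brand et al.~\cite{BCKLMPS24}. On a fixed graph it can detect the first request that cannot be served. It works on the dual side and maintains neither a flow nor paths.

\paragraph*{Our Results.}
We solve the problem deterministically in total time $(m+q)\,m^{o(1)}$ for $q$ requests and polynomially bounded capacities. For unit capacities, a Las Vegas algorithm also outputs the augmenting paths. Its expected total time is $m^{1+o(1)}+O(q)$, and the expected total length of the paths is $O(m\log^2 m)$ (Theorem~\ref{thm:main}). These bounds hold against an adaptive adversary.

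For online bipartite matching we obtain almost-linear time and the $O(n\log^2 n)$ changes of~\cite{BHR19} simultaneously (Theorem~\ref{thm:matching}). For online parametric minimum cut we obtain a deterministic almost-linear time algorithm (Theorem~\ref{thm:parametric}). Table~\ref{tab:comparison} compares these bounds with earlier ones.

\begin{table}[htbp]
\centering
\begin{tabular}{llll}
\hline
Problem & Total time & Changes & Reference\\
\hline
Online maximum matching & $O(m\sqrt n)$ & $O(n\sqrt n)$ & \cite{BLSZ14}\\
 & $O(m\sqrt{n\log n})$ & $O(n\log^2 n)$ & \cite{BHR19}\\
 & $m^{1+o(1)}$ & $O(n\log^2 n)$ & Theorem~\ref{thm:matching}\\
\hline
Online parametric minimum cut & $O(nm\log(n^2/m))$ & & \cite{GGT89}\\
 & $m^{1+o(1)}$ & & Theorem~\ref{thm:parametric}\\
\hline
\end{tabular}
\caption{Exact online algorithms. The bounds of Theorem~\ref{thm:matching} hold in expectation. The last two rows are for $O(m)$ capacity changes in total, and Theorem~\ref{thm:parametric} assumes polynomially bounded integer capacities.}
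\label{tab:comparison}
\end{table}

Our problem contains static maximum flow, so the factor $m^{o(1)}$ cannot be removed without improving on the static algorithms. We do not support arbitrary edge deletions in addition to requests. Our result thus complements the algorithms for edge deletions and does not subsume them.

\paragraph*{Techniques.}
We maintain a fractional flow that serves the demands and in addition leaves a positive \emph{surplus} at every node. It is kept close to the minimizer of a barrier function by the min-ratio cycle data structure of Chen et al.~\cite{CKLMP24}, our only black box. There are two new ingredients.

(1) That data structure has been used for updates that \emph{enlarge} the set of feasible flows. A request shrinks this set. We serve it in small increments taken from the surplus of the requesting node, and every increment raises the barrier. Our flow is only centered in a weak sense, so we cannot charge the increments to changes of the exact minimizer. We count them combinatorially instead. As in Liu's work~\cite{Liu25}, weak centrality yields node prices that are used only in the analysis. By growing a ball in these prices we show that a node with little surplus can be added cheaply to \emph{any} given cut. Hence all such nodes, over the entire execution, lie behind one growing cut of small capacity. This plays the role that server necessities play in the analysis of~\cite{BHR19}, but it needs neither optimality nor monotonicity of the fractional solution.

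(2) We find augmenting paths by a random walk that is guided by the difference between the fractional and the integral flow. Goel, Kapralov, and Khanna~\cite{GKK13} use such walks in regular bipartite graphs, starting from a random unmatched node. Our walk has to succeed from a node chosen by the adversary. We give the surpluses a logarithmic weight in the barrier, and show that the walk then hits the source before it can drift into a more congested region. Its length is inversely proportional to the surplus at its starting point, whatever the integral flow is. The cut from (1) bounds the sum of these lengths.

\paragraph*{Outline.}
Section~\ref{sec:prelim} fixes notation and states the black box. Section~\ref{sec:fractional} presents the data structure for the fractional flow, which already maintains the reachable set. Section~\ref{sec:paths} extracts augmenting paths from it and derives the main theorems.

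\section{Preliminaries}\label{sec:prelim}

The graph $G=(V,E)$ may have parallel edges, but it has no loops and no edges entering $s$. Capacities $u_e$ are integers between $1$ and $U=m^{O(1)}$. We assume that upper bounds $n\le m$ on the numbers of nodes and edges are known in advance.\footnote{Otherwise we double a bound whenever it is exceeded, rebuild the data structure of Section~\ref{sec:fractional}, and issue the current demands as requests. This costs a factor $O(\log m)$ in all bounds.} We write $V^-=V\setminus\{s\}$, and $\deg(v)$ for the current number of edges incident to $v$. For a vector $x$ and a set $A$ of indices, $x(A)$ is the sum of the entries in $A$. The set of edges entering $X\subseteq V^-$ is $\inc(X)$.

A \emph{flow} is a vector $f$ with $0\le f_e\le u_e$ for all $e\in E$. We write $\net_f(v)$ for its inflow minus its outflow at $v$. The flow \emph{serves} $d\ge0$ if $\net_f(v)=d_v$ for all $v\in V^-$, and $d$ is \emph{feasible} if some flow serves it. An edge $e=(v,w)$ has two \emph{residual arcs}: $(v,w)$ with capacity $u_e-f_e$, and $(w,v)$ with capacity $f_e$. The arcs of positive capacity form the \emph{residual graph} $G_f$. The total capacity of the residual arcs entering $X\subseteq V^-$ is
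\begin{equation}\label{eq:res}
\res_f(X)=u(\inc(X))-\net_f(X).
\end{equation}
For feasible, possibly fractional, demands $d$ and $v\in V^-$, let
\[
r_v=\min\{\,u(\inc(X))-d(X) \mid v\in X\subseteq V^-\}.
\]

\begin{lemma}\label{lem:cuts}
For feasible $d$, the number $r_v\ge0$ is the largest amount by which $d_v$ can be raised without losing feasibility. If $d$ is integral and $F$ serves $d$, then $r_v\ge1$ if $v$ is reachable from $s$ in $G_F$, and $r_v=0$ otherwise. Neither raising a demand nor an arrival increases $r_v$ for an existing node $v$.
\end{lemma}

\begin{proof}
By the max-flow min-cut theorem, $d$ is feasible if and only if $d(X)\le u(\inc(X))$ for all $X\subseteq V^-$. This gives the first claim. By~\eqref{eq:res}, $r_v$ is the minimum of $\res_F(X)$ over all $X\ni v$, and it is an integer when $d$ is integral. This gives the second claim. For the third, note that an arrival adds no edge entering a set of existing nodes.
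\end{proof}

A \emph{circulation} in a directed graph is a real vector on the arcs, with entries of either sign, whose net inflow is zero at every node. For lengths $\ell$ we write $\|\Delta\|_\ell=\sum_a\ell_a|\Delta_a|$.

\begin{theorem}[Min-ratio cycle solver~\cite{CKLMP24}]\label{thm:solver}
There is a number $\gamma=m^{o(1)}$, $\gamma\ge1$, and a deterministic data structure with the following properties, where $\delta=1/(100\gamma)$. It stores a directed multigraph with $O(m)$ arcs. Each arc $a$ has a value $x_a$, a gradient $\tilde g_a$, and a length $\tilde\ell_a\ge m^{-O(1)}$, all at most $m^{O(1)}$ in absolute value. It supports these operations.
\begin{itemize}
\item Insert an arc, overwrite the three numbers of an arc, or read the value of an arc.
\item \textsc{Step}. This either certifies that $\tilde g^\top\Delta\ge-\frac14\|\Delta\|_{\tilde\ell}$ for all circulations $\Delta$, or it adds to $x$ a circulation $\Delta$ with $\|\Delta\|_{\tilde\ell}=\delta$ and $\tilde g^\top\Delta\le-\delta/\gamma$. In the second case it reports a set of arcs. The set contains every arc $a$ whose value has moved by more than $\delta/\tilde\ell_a$ since $a$ was last inserted, overwritten, or reported.
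\end{itemize}
Initialization takes time $m^{1+o(1)}$, each operation takes amortized time $m^{o(1)}$, and $t$ calls of \textsc{Step} report at most $t\cdot m^{o(1)}$ arcs in total.
\end{theorem}

This is the solver of \cite[Definition~3.7 and Theorem~3.8]{CKLMP24}; see also \cite[Section~2.2]{Liu25}. The interface given there lists overwriting and reading only for reported arcs. The construction provides both for every arc. Its min-ratio cycle structure is fully dynamic, so overwriting is a deletion followed by an insertion. The values are kept in dynamic trees, from which the solver reads them whenever it reports an arc. As in those papers, we compute with numbers of polylogarithmically many bits and do not spell out the rounding of step sizes, gradients, and lengths.

\section{Fractional Flow Data Structure}\label{sec:fractional}

This section solves the problem without producing paths. We never store a flow that serves the demands exactly. We store a fractional flow that delivers slightly too much everywhere, and we read all answers from the amount by which it does so.

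\begin{proposition}\label{prop:fractional}
There is a deterministic data structure that processes any sequence of arrivals and $q$ requests in total time $(m+q)\,m^{o(1)}$. It returns the correct amount for every request. After every operation it stores one bit per node that tells whether the node is reachable from $s$ in the residual graph.
\end{proposition}

\subsection{Algorithm Description}

\paragraph{Parameters.}
Let $p=\lceil m/n\rceil$ and
\[
K=\lceil100\ln(16m)\rceil,\qquad M=4mK,\qquad
\eps=\frac1{300M^2},\qquad \rho=\frac{\eps}{8M},\qquad \theta=\frac1{60M}.
\]
Each $v\in V^-$ has a \emph{padded degree} $\kappa_v=\deg(v)+p$ and a \emph{weight} $\mu_v=K\kappa_v$. Both grow when arrivals add edges at $v$. At all times $\kappa(V^-)\le2m+np\le4m$, and so $\mu(V^-)\le M$.

\paragraph{State and Barrier.}
The state consists of the demands $d$ and a flow $f$. The demands are fractional while a request is being processed and integral otherwise. The \emph{surplus} and the \emph{relative surplus} of $v\in V^-$ are
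\[
\sigma_v=\net_f(v)-d_v+\eps\mu_v \qquad\text{and}\qquad \tau_v=\sigma_v/\mu_v .
\]
The term $\eps\mu_v$ is a small artificial supply that lets even unreachable nodes have positive surplus. We call the numbers $f_e$, $u_e-f_e$, and $\tau_v$ the \emph{slacks}, and we keep all of them positive. The slack $\tau_v$ has \emph{multiplicity} $\mu_v$, and all other slacks have multiplicity $1$. The multiplicities sum to at most $2M$. Let
\[
\varphi(\xi)=-\ln\xi+\frac\rho\xi \qquad\text{and}\qquad h(\xi)=-\varphi'(\xi)=\frac1\xi+\frac\rho{\xi^2}.
\]
The function $\varphi$ is convex and decreasing. Its second term only serves to keep all numbers polynomially bounded. The barrier is
\[
\Phi=\sum_{e\in E}\bigl(\varphi(f_e)+\varphi(u_e-f_e)\bigr)+\sum_{v\in V^-}\mu_v\,\varphi(\tau_v).
\]

Let $H$ be the graph $G$ with an additional arc $(v,s)$ for every $v\in V^-$. An edge $e$ has value $f_e$, and the arc $(v,s)$ has value $\sigma_v$. Adding a circulation of $H$ to the values changes $f$ and $\sigma$ consistently. The gradient $g$ of $\Phi$ with respect to the values, and the lengths $\ell$, are given by
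\begin{align*}
g_e&=h(u_e-f_e)-h(f_e), & \ell_e&=h(u_e-f_e)+h(f_e),\\
g_{(v,s)}&=-h(\tau_v), & \ell_{(v,s)}&=h(\tau_v).
\end{align*}

\begin{definition}
A state with positive slacks is \emph{centered} if $g^\top\Delta\ge-\frac13\|\Delta\|_\ell$ for every circulation $\Delta$ of $H$.
\end{definition}

\paragraph{Operations.}
We store $H$ in the solver of Theorem~\ref{thm:solver}. To \emph{refresh} an arc means to overwrite its stored gradient and length with the current $g_a$ and $\ell_a$. We refresh an arc whenever the solver reports it, and whenever we change its value or the weight of its node ourselves. When we refresh $(v,s)$, we set the bit of $v$ to ``reachable'' if and only if $\tau_v\ge\theta$. The procedure \textsc{Center} calls \textsc{Step} and refreshes the reported arcs until the solver returns a certificate.

At initialization and at each arrival, we set $f_e=\eps/2$ on every new edge. We update the weights and surpluses of the endpoints and call \textsc{Center}. Requests are handled by Procedure~\ref{alg:request}.

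\begin{procedure}[htbp]
\caption{Request($v$, $k$)}
\label{alg:request}
$b\gets0$\;
\While{true}{
  \lIf{$\tau_v<\theta$}{$k\gets\min(k,\lceil b\rceil)$}\label{line:cap}
  \lIf{$b=k$}{\Return $b$}
  $\eta\gets\min(\tau_v/2,\;k-b)$\;
  $d_v\gets d_v+\eta$, $b\gets b+\eta$\label{line:increment} \tcp*{lowers $\sigma_v$ by $\eta$}
  Refresh $(v,s)$ and call \textsc{Center}\;
}
\end{procedure}

We call an execution of Line~\ref{line:increment} an \emph{increment}. An increment lowers $\tau_v$ by at most a factor of two. At initialization all slacks are at least $\eps/2$. A later edge raises the surplus of its tail, if this is not $s$, by $\eps K-\eps/2>0$. So these changes keep all slacks positive.

\subsection{Correctness}

We first check that \textsc{Center} does what its name says. We then show that in a centered state, $\tau_v$ approximates $r_v$ up to a polynomial factor. This is accurate enough because $r_v$ is an integer between operations.

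\begin{lemma}\label{lem:center}
Every call of \textsc{Step} that adds a circulation keeps all slacks positive and lowers $\Phi$ by at least $\delta/(2\gamma)$. When \textsc{Center} returns, the state is centered, and every slack is within a factor $1\pm2\delta$ of its value at the last refresh of its arc.
\end{lemma}

\begin{proof}
Before a step, the value of each arc $a$ is within $\delta/\tilde\ell_a$ of its value at its last refresh. The step moves it by at most $\delta/\tilde\ell_a$. For each slack $\xi$ of the arc, taken at the last refresh, we have $\tilde\ell_a\ge h(\xi)\ge1/\xi$. So on the whole segment traversed by the step, each slack is within a factor $1\pm2\delta$ of its value at the last refresh. As $\delta\le1/100$, its image under $h$ is within a factor $1\pm5\delta$. Hence, on this segment,
\[
|g_a-\tilde g_a|\le5\delta\,\tilde\ell_a \qquad\text{and}\qquad \ell_a\ge(1-5\delta)\,\tilde\ell_a .
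\]
Integrating the gradient along the segment shows that $\Phi$ changes by at most
$\tilde g^\top\Delta+5\delta\|\Delta\|_{\tilde\ell}\le-\delta/\gamma+5\delta^2\le-\delta/(2\gamma)$.

The same estimates hold when the solver returns a certificate. Then every circulation $\Delta$ satisfies
\[
g^\top\Delta\ge-\Bigl(\frac14+5\delta\Bigr)\|\Delta\|_{\tilde\ell}\ge-\frac{0.3}{0.95}\,\|\Delta\|_\ell\ge-\frac13\|\Delta\|_\ell. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:prices}
In a centered state with feasible demands, all slacks are at least $\rho$. Moreover, there are \emph{prices} $y\in\mathbb R^V$ with $y_s=0$ such that
\begin{enumerate}
\item[(a)] $2/3\le y_v\tau_v\le3$ for every $v\in V^-$, and
\item[(b)] every residual arc $(v,w)$ of $f$, with capacity $\alpha$, satisfies $\alpha\,(y_w-y_v)\le3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a flow that serves $d$ and move each of its entries by at most $\eps/2$ into the interval $[\eps/2,u_e-\eps/2]$. The resulting flow $f'$ has surplus at least $\eps\mu_v-\eps\deg(v)/2\ge\eps\mu_v/2$ at each node $v$. So all its slacks are at least $\eps/2$.

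Let $\xi_i$ and $\xi_i'$ be the slacks of $f$ and $f'$, and let $\nu_i$ be their multiplicities. The difference $\Delta$ between the values for $f'$ and for $f$ is a circulation of $H$, with
\[
g^\top\Delta=-\sum_i\nu_ih(\xi_i)(\xi_i'-\xi_i)
\qquad\text{and}\qquad
\|\Delta\|_\ell\le\sum_i\nu_ih(\xi_i)(\xi_i'+\xi_i).
\]
Since the state is centered, $\sum_i\nu_ih(\xi_i)\xi_i'\le2\sum_i\nu_ih(\xi_i)\xi_i$. Let $\xi$ be the smallest slack of $f$. The left side is at least $h(\xi)\eps/2$. The function $\xi h(\xi)=1+\rho/\xi$ is decreasing, so the right side is at most $4M\xi h(\xi)$. Thus $\xi\ge\eps/(8M)=\rho$. In particular,
\begin{equation}\label{eq:h}
1\le\xi_i\,h(\xi_i)\le2\qquad\text{for every slack }\xi_i .
\end{equation}

Now allow each arc $a$ of $H$ to be traversed forward at cost $g_a+\ell_a/3$ and backward at cost $-g_a+\ell_a/3$. Because the state is centered, there is no cycle of negative cost. Let $y_v$ be the distance from $s$ to $v$ under these costs. Then $|y_w-y_v-g_a|\le\ell_a/3$ for every arc $a=(v,w)$ of $H$. For the arc $(v,s)$ this says that $\frac23h(\tau_v)\le y_v\le\frac43h(\tau_v)$. For an edge $e=(v,w)$ it implies $y_w-y_v\le\frac43h(u_e-f_e)$ and $y_v-y_w\le\frac43h(f_e)$. Together with~\eqref{eq:h}, this gives (a) and (b).
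\end{proof}

For $X\subseteq V^-$ define
\[
c(X)=u(\inc(X))-d(X)+\eps\mu(X).
\]
This quantity does not depend on $f$, and it is nonnegative for feasible demands. By~\eqref{eq:res}, every flow $f$ satisfies
\begin{equation}\label{eq:c}
c(X)=\sigma(X)+\res_f(X).
\end{equation}
The next lemma is the core of the analysis. It is important that $T$ is arbitrary, since we will later apply it to a set that was built from the prices of many earlier states.

\begin{lemma}\label{lem:ball}
Consider a centered state with feasible demands. For every $T\subseteq V^-$ and every $v\in V^-\setminus T$, there is a set $Z\subseteq V^-\setminus T$ with $v\in Z$ and
\[
c(T\cup Z)\le c(T)+27\,\tau_v\,\mu(Z).
\]
\end{lemma}

\begin{proof}
Let $y$ be the prices of Lemma~\ref{lem:prices}, and let $Y=y_v$. For $t\in[Y/2,Y]$ let
\[
Z_t=\{z\in V^-\setminus T\mid y_z\ge t\}.
\]
These sets are nested and contain $v$. Let $\beta(t)$ be the total capacity of the residual arcs from $V\setminus(T\cup Z_t)$ to $Z_t$. A residual arc that enters $T\cup Z_t$ either enters $T$ or is counted in $\beta(t)$. So~\eqref{eq:c} gives
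\begin{equation}\label{eq:marginal}
c(T\cup Z_t)-c(T)\le\sigma(Z_t)+\beta(t).
\end{equation}
By Lemma~\ref{lem:prices}(a), $\sigma(Z_t)\le3\mu(Z_t)/t\le6\mu(Z_t)/Y$.

Split $[Y/2,Y]$ into $K$ intervals of length $Y/(2K)$. Since $1\le\kappa(Z_t)\le4m<2^K$, one of them, say $[t_1,t_2]$, satisfies $\kappa(Z_{t_1})\le2\kappa(Z_{t_2})$. A residual arc $(w,z)$ is counted in $\beta(t)$ only if $y_w<t\le y_z$. By Lemma~\ref{lem:prices}(b), it therefore contributes at most $3$ to the integral of $\beta$ over $[t_1,t_2]$. Only arcs whose head is in $Z_{t_1}$ contribute. There are at most $\kappa(Z_{t_1})$ of them, because each edge incident to $z$ has exactly one residual arc with head $z$. Hence some $t\in[t_1,t_2]$ satisfies
\[
\beta(t)\le\frac{2K}{Y}\cdot3\,\kappa(Z_{t_1})\le\frac{12K\,\kappa(Z_t)}{Y}=\frac{12\,\mu(Z_t)}{Y}.
\]
For this $t$, the right side of~\eqref{eq:marginal} is at most $18\mu(Z_t)/Y$. Finally, $1/Y\le3\tau_v/2$.
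\end{proof}

\begin{lemma}\label{lem:estimate}
In a centered state with feasible demands, every $v\in V^-$ satisfies
\[
\frac{r_v}{27M}+\frac\eps{27}\;\le\;\tau_v\;\le\;r_v+\eps M .
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:ball} with $T=\emptyset$ gives a set $Z\ni v$ with $r_v+\eps\mu(Z)\le c(Z)\le27\tau_v\mu(Z)$. Since $\mu(Z)\le M$, the lower bound follows. For the upper bound, let $X$ attain the minimum in the definition of $r_v$. Then $\tau_v\le\sigma_v\le c(X)\le r_v+\eps M$ by~\eqref{eq:c}.
\end{proof}

\begin{lemma}\label{lem:correct}
The demands are feasible at all times, Procedure~\ref{alg:request} returns the correct amount, and all bits are correct after every operation.
\end{lemma}

\begin{proof}
Arrivals preserve feasibility. Consider a request $(v,k)$, and let the integer $r$ be the value of $r_v$ when it starts. During the request we have $r_v=r-b$, so we must show that $b\le r$ remains true. Every iteration starts in a centered state.

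If $\tau_v\ge\theta$, then $\eps M\le\theta/2\le\tau_v/2$. Lemma~\ref{lem:estimate} then gives $\eta\le\tau_v/2\le\tau_v-\eps M\le r-b$. If $\tau_v<\theta$, the same lemma gives $r-b<1$, and so $\lceil b\rceil=r$. In this case Line~\ref{line:cap} replaces $k$ by $\min(k,r)$, and $\eta\le k-b\le r-b$. Thus $b\le r$ throughout. At the end $b=k$, where $k$ is either the requested amount or the minimum of that amount and $r$. In both cases $b$ is correct. (Termination follows from Lemma~\ref{lem:increments} below.)

After an operation the demands are integral. By Lemmas~\ref{lem:cuts} and~\ref{lem:estimate}, a reachable node has $\tau_v\ge1/(27M)$, and an unreachable node has $\tau_v\le1/(300M)$. By Lemma~\ref{lem:center}, the value that we compared with $\theta=1/(60M)$ at the last refresh differs from $\tau_v$ by at most $2\%$. So the bit is correct.
\end{proof}

\subsection{Running Time Analysis}

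Increments are small when $\tau_v$ is small, and a single request may need many of them. We show that only little demand can ever be added at such nodes. Call a node \emph{$\lambda$-tight} from the first moment at which it has $\tau_v\le\lambda$ in a centered state. It stays $\lambda$-tight even if $\tau_v$ grows again.

\begin{lemma}\label{lem:budget}
For every $\lambda>0$ and every sequence of operations, the total demand added at nodes while they are $\lambda$-tight is at most $54\lambda M$.
\end{lemma}

\begin{proof}
If $\lambda<\eps/27$, then by Lemma~\ref{lem:estimate} no node ever becomes $\lambda$-tight. So let $\eps\le27\lambda$. For the analysis we maintain a set $T$, initially empty, that contains all $\lambda$-tight nodes. Whenever a node $v\notin T$ becomes $\lambda$-tight, we add to $T$ the set $Z$ of Lemma~\ref{lem:ball}. We follow the value $c(T)$, which starts at zero and is never negative.

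Adding a set $Z$ raises $c(T)$ by at most $27\lambda\mu(Z)$. These sets are disjoint and weights only grow, so this amounts to at most $27\lambda M$ in total. An arrival adds no edge entering $T$. It changes $c(T)$ only through the term $\eps\mu(T)$, which amounts to at most $\eps M\le27\lambda M$ in total. Changes of $f$ do not affect $c(T)$, and neither does demand added outside $T$. Adding demand $\eta$ at a node of $T$ lowers $c(T)$ by $\eta$. The claim follows.
\end{proof}

\begin{lemma}\label{lem:increments}
There are $O(m\log^2m)$ increments with $\eta=\tau_v/2$. Every other increment is the last one of its request.
\end{lemma}

\begin{proof}
Let $\lambda$ be a power of two. An increment with $\eta=\tau_v/2$ and $\lambda/2<\tau_v\le\lambda$ adds more than $\lambda/4$ at a $\lambda$-tight node. By Lemma~\ref{lem:budget} there are at most $216M$ of these. At every increment we have $\eps/27\le\tau_v\le U+1$, so only $O(\log m)$ values of $\lambda$ occur. Every other increment has $\eta=k-b$.
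\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fractional}]
By Lemma~\ref{lem:correct}, it remains to bound the time. We bound all increases of $\Phi$.

An increment starts in a centered state. By~\eqref{eq:h} it raises $\Phi$ by at most
\[
\eta\,h(\tau_v/2)\le2\tau_vh(\tau_v)\le4 .
\]
Each slack of a new edge or a new node starts at $\eps/2$ or more. It contributes at most $\varphi(\eps/2)=O(\log m)$ per unit of multiplicity. A new edge also adds $K$ to the weight of its tail $v\neq s$ and some $\sigma'\ge\eps K/2$ to its surplus. By convexity,
\[
(\mu_v+K)\,\varphi\Bigl(\frac{\sigma_v+\sigma'}{\mu_v+K}\Bigr)\le\mu_v\,\varphi\Bigl(\frac{\sigma_v}{\mu_v}\Bigr)+K\varphi(\eps/2).
\]
Hence initialization and arrivals together contribute at most $2M\varphi(\eps/2)=O(m\log^2m)$.

Let $q'\le\min(q,mU)$ be the number of requests that are granted a positive amount. By Lemma~\ref{lem:increments}, the initial value of $\Phi$ and all its increases sum to $O(m\log^2m+q')$. All slacks are at most $U+1$, so the logarithmic terms of $\Phi$ sum to at least $-2M\ln(U+1)$. This has two consequences. First, every term $\rho/\xi$ of $\Phi$ is at most $m^{O(1)}$. By induction over the steps, all numbers passed to the solver are therefore in the range that Theorem~\ref{thm:solver} requires. Second, by Lemma~\ref{lem:center}, only $O(\gamma^2(m\log^2m+q'))$ calls of \textsc{Step} add a circulation.

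Each call of \textsc{Center} ends with one more call of \textsc{Step}. Apart from refreshing reported arcs, we use a constant number of further solver operations per node, edge, increment, and request. By Theorem~\ref{thm:solver}, the total time is $(m+q)\,m^{o(1)}$.
\end{proof}

\section{Augmenting Paths via Random Walks}\label{sec:paths}

We now let all capacities be $1$ and let every request ask for one unit. Next to the data structure of Section~\ref{sec:fractional}, we maintain a flow $F\in\{0,1\}^E$ that serves the demands. Its residual graph $G_F$ is $G$ with the used edges reversed. We make no attempt to keep $F$ close to $f$.

\subsection{Algorithm Description}

For an arc $a$ of $G_F$ that comes from the edge $e$, let $\psi_a=|f_e-F_e|\in(0,1)$. The \emph{walk} moves backward in $G_F$ and stops when it reaches $s$. At a node $z\ne s$, one step works as follows. Choose $i\in\{1,\dots,\kappa_z\}$ uniformly at random. If $i\le\deg(z)$ and the $i$-th edge incident to $z$ appears in $G_F$ as an arc $a=(w,z)$, then move to $w$ with probability $\psi_a$. In all other cases stay at $z$. A step reads at most one value from the solver.

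\begin{procedure}[htbp]
\caption{Augment($v$)}
\label{alg:augment}
\lIf{the bit of $v$ is ``unreachable''}{\Return ``no path''}
\Repeat{the walk has reached $s$}{
  Run a new walk from $v$ for $\lfloor1/\tau_v\rfloor$ steps\;
}
Remove the cycles from the last walk to get a simple path $P$ from $s$ to $v$ in $G_F$\;
Augment $F$ along $P$, and call \textsc{Request}$(v,1)$\;
\Return $P$\;
\end{procedure}

Procedure~\ref{alg:augment} handles a request. New edges get $F_e=0$. The bits are correct, so a node is rejected only if it has no path. Otherwise $P$ is an augmenting path, the call of \textsc{Request} grants one unit, and $F$ serves the new demands. Thus the output is always correct, and randomness affects only the running time and the choice of paths.

\subsection{Running Time Analysis}

The walks run in a centered state with integral demands. Let $y$ be its prices. We use two properties of $\psi$. Write $I_z$ and $O_z$ for the sums of $\psi$ over the arcs of $G_F$ that enter and leave $z$. Since $\psi$ is the vector $f-F$ oriented along $G_F$, and $F$ serves $d$,
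\begin{equation}\label{eq:leak}
I_z-O_z=\net_f(z)-d_z=K\kappa_z\,(\tau_z-\eps)\qquad\text{for all }z\in V^-.
\end{equation}
For an arc $a=(w,z)$ of $G_F$, the number $\psi_a$ is the capacity of the opposite residual arc $(z,w)$ of $f$. So Lemma~\ref{lem:prices}(b) gives
\begin{equation}\label{eq:drift}
\psi_a\,(y_w-y_z)\le3 .
\end{equation}
The first property pushes the walk out of any region of low price. The second keeps it from climbing to higher prices quickly.

\begin{lemma}\label{lem:walk}
If $v$ is reachable in $G_F$, then a walk from $v$ reaches $s$ within $\lfloor1/\tau_v\rfloor$ steps with probability at least $1/2$.
\end{lemma}

\begin{proof}
Let $t=\lfloor1/\tau_v\rfloor$ and $Y=24/\tau_v$. With unit capacities, $\tau_v\le\eps+1/K\le1$. Therefore $Y/48\le t\le Y/24$. Also $y_v\le Y/8$ by Lemma~\ref{lem:prices}(a). Let $W=\{z\in V^-\mid y_z\le Y\}$. If the walk does not reach $s$ within $t$ steps, then it visits a node of price more than $Y$, or it stays in $W$. We bound the probability of each event by $1/4$.

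By~\eqref{eq:drift}, the expected value of the positive part of the price change in one step from $z$ is at most $3\deg(z)/\kappa_z\le3$. So the largest price seen in $t$ steps has expectation at most $y_v+3t\le Y/4$. By Markov's inequality, it exceeds $Y$ with probability at most $1/4$.

Since $v$ is reachable, Lemma~\ref{lem:estimate} gives $Y\le648M$, and so $\eps\le1/(6Y)$. For $z\in W$, Lemma~\ref{lem:prices}(a) then gives
\[
\tau_z-\eps\ge\frac2{3Y}-\frac1{6Y}=\frac1{2Y}.
\]
Let $\Pi(w,z)$ be the probability that a step from $w$ ends at $z$. We have $\kappa_z\Pi(z,z)=\kappa_z-I_z$. For $w\ne z$, the product $\kappa_w\Pi(w,z)$ is the sum of $\psi$ over the arcs from $z$ to $w$. By~\eqref{eq:leak}, every $z\in W$ thus satisfies
\[
\sum_{w\in W}\kappa_w\,\Pi(w,z)\le\kappa_z-I_z+O_z\le e^{-K/(2Y)}\,\kappa_z .
\]
The starting distribution is entrywise at most $\kappa$. By induction on $j$, the probability that the walk stays in $W$ for $j$ steps and is then at $z$ is at most $e^{-jK/(2Y)}\kappa_z$. So it stays in $W$ for $t$ steps with probability at most
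\[
\kappa(V^-)\,e^{-tK/(2Y)}\le4m\,e^{-K/96}\le\frac14 . \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:steps}
The expected total number of steps of all walks is $O(m\log^2m)$, even against an adaptive adversary.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:walk} holds for every flow $F$ that serves the demands. So, conditioned on everything that happened before, a granted request at $v$ uses at most $2/\tau_v$ steps in expectation. Here $\tau_v\in[1/(27M),1]$ is taken at the start of the request. It suffices to bound the sum of $1/\tau_v$ over the granted requests, for every sequence of operations.

Let $\lambda$ be a power of two. A granted request that starts with $\lambda/2<\tau_v\le\lambda$ adds one unit of demand at a $\lambda$-tight node. By Lemma~\ref{lem:budget} there are at most $54\lambda M$ such requests, so they contribute at most $108M$ to the sum. Only $O(\log m)$ values of $\lambda$ occur, and $M=O(m\log m)$.
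\end{proof}

\subsection{Reachability, Matching, and Parametric Cuts}

\begin{theorem}\label{thm:main}
Consider a directed graph with a source and polynomially bounded integer capacities that undergoes arrivals and $q$ requests, and that has at most $m$ nodes and edges.
\begin{enumerate}
\item There is a deterministic algorithm with total time $(m+q)\,m^{o(1)}$ that answers all requests exactly and maintains, with constant query time, the set of nodes reachable from the source in the residual graph.
\item For unit capacities and unit requests, there is a Las Vegas algorithm that also maintains an integral flow serving the demands and outputs an augmenting path for every granted request. Against an adaptive adversary, its expected total time is $m^{1+o(1)}+O(q)$, and the expected total length of the paths is $O(m\log^2m)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first part is Proposition~\ref{prop:fractional}. In the second part, a rejected request takes constant time. At most $m$ requests are granted, so the data structure takes time $m^{1+o(1)}$ for them and for the arrivals. Each step of a walk takes amortized time $m^{o(1)}$, and a path is no longer than the walk it comes from. Now apply Lemma~\ref{lem:steps}.
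\end{proof}

The padding $p$ has played no role so far. It is what makes the number of changes to a matching depend on $n$ and not on $m$.

\begin{theorem}\label{thm:matching}
Let the clients of a simple bipartite graph with $n$ nodes and $m\ge n$ edges arrive online, each with its edges to the servers. There is a Las Vegas algorithm that explicitly maintains a maximum matching after every arrival. Against an adaptive adversary, its expected total time is $m^{1+o(1)}$, and the expected total number of changes to the matching is $O(n\log^2n)$. The size of a maximum matching can be maintained deterministically in total time $m^{1+o(1)}$.
\end{theorem}

\begin{proof}
Add a source $s$ with an edge to every server, and direct all other edges from servers to clients. All capacities are $1$. When a client arrives, add it with its incoming edges and request one unit for it. The used edges between servers and clients form a matching that covers exactly the clients whose requests were granted. A request is granted if and only if the new client can be matched together with the previously granted ones. The matchable sets of clients form a matroid, so this greedy rule keeps the matching maximum. The time bounds follow from Theorem~\ref{thm:main}.

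In $G_F$ every server has exactly one incoming arc. It comes from $s$ if the server is free, and from its client otherwise. So, conditioned on the past, a step of a walk leaves a server with probability at most $1/p$. An augmenting path changes at most two matching edges per server on it, and the walk has left each of these servers at least once. By Lemma~\ref{lem:steps}, the expected number of changes is $O(m\log^2m/p)=O(n\log^2n)$.
\end{proof}

The last theorem is the monotone setting of~\cite{GGT89} with all edges reversed. The changes need not come from a fixed one-parameter family.

\begin{theorem}\label{thm:parametric}
Consider a network with source $s$, sink $t$, at most $m$ nodes and edges, and capacities that are polynomially bounded nonnegative integers at all times. It undergoes $q$ online updates. Each update raises the capacity of an edge into $t$ or lowers the capacity of an edge out of $s$, by an arbitrary integer amount. There is a deterministic algorithm with total time $(m+q)\,m^{o(1)}$ that maintains the exact value of a maximum flow and the smallest source side of a minimum cut.
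\end{theorem}

\begin{proof}
Edges into $s$ and out of $t$ are irrelevant, and an edge $(s,t)$ adds its capacity to every cut, so we ignore such edges. Treat missing edges $(v,t)$ as edges of capacity zero. Every $s$-$t$ cut contains exactly one of $(s,v)$ and $(v,t)$. So lowering $(s,v)$ by $k$ has the same effect on all cuts as raising $(v,t)$ by $k$ and then subtracting $k$ from every cut value. It therefore suffices to handle increases at $t$, and we treat the initial capacities at $t$ as increases too.

Run the algorithm of Theorem~\ref{thm:main} on the network without $t$. When $(v,t)$ is raised by $k$, issue the request $(v,k)$. A flow that serves $d$ extends to an $s$-$t$ flow of value $d(V^-)$ by sending $d_v$ units along each edge $(v,t)$. If such an edge is not saturated, then some request at $v$ was not granted in full. By Lemma~\ref{lem:cuts}, $v$ has been unreachable ever since. Hence $t$ is unreachable in the residual graph, and the flow is maximum. The set of reachable nodes is then the smallest source side of a minimum cut.
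\end{proof}

\begin{thebibliography}{BCK+24}

\bibitem[BCK+24]{BCKLMPS24}
J.~van den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, S.~Meierhans, M.~Probst Gutenberg, and S.~Sachdeva.
Almost-linear time algorithms for decremental graphs: Min-cost flow and more via duality.
FOCS 2024. arXiv:2407.10830.

\bibitem[BHR19]{BHR19}
A.~Bernstein, J.~Holm, and E.~Rotenberg.
Online bipartite matching with amortized $O(\log^2 n)$ replacements.
\emph{Journal of the ACM} 66(5), 2019.

\bibitem[BLS23]{BLS23}
J.~van den Brand, Y.~P. Liu, and A.~Sidford.
Dynamic maxflow via dynamic interior point methods.
STOC 2023. arXiv:2212.06315.

\bibitem[BLSZ14]{BLSZ14}
B.~Bosek, D.~Leniowski, P.~Sankowski, and A.~Zych.
Online bipartite matching in offline time.
FOCS 2014.

\bibitem[BPW19]{BPW19}
A.~Bernstein, M.~Probst, and C.~Wulff-Nilsen.
Decremental strongly-connected components and single-source reachability in near-linear time.
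STOC 2019.

\bibitem[CHI+16]{CHILP16}
S.~Chechik, T.~D. Hansen, G.~F. Italiano, J.~{\L}\k{a}cki, and N.~Parotsidis.
Decremental single-source reachability and strongly connected components in $\tilde O(m\sqrt n)$ total update time.
FOCS 2016.

\bibitem[CK24]{CK24}
J.~Chuzhoy and S.~Khanna.
Maximum bipartite matching in $n^{2+o(1)}$ time via a combinatorial algorithm.
STOC 2024.

\bibitem[CKL+22]{CKLPPS22}
L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva.
Maximum flow and minimum-cost flow in almost-linear time.
FOCS 2022. arXiv:2203.00671.

\bibitem[CKL+24]{CKLMP24}
L.~Chen, R.~Kyng, Y.~P. Liu, S.~Meierhans, and M.~Probst Gutenberg.
Almost-linear time algorithms for incremental graphs: Cycle detection, SCCs, $s$-$t$ shortest path, and minimum-cost flow.
STOC 2024. arXiv:2311.18295.

\bibitem[CLMW26]{CLMW26}
B.~Cui, H.~Li, X.~Miao, and H.~Wang.
Partially dynamic single-source shortest paths in almost-linear time.
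arXiv:2610.07468, 2026.

\bibitem[Dah16]{Dah16}
S.~Dahlgaard.
On the hardness of partially dynamic graph problems and connections to diameter.
ICALP 2016. arXiv:1602.06705.

\bibitem[ES81]{ES81}
S.~Even and Y.~Shiloach.
An on-line edge-deletion problem.
\emph{Journal of the ACM} 28(1), 1981.

\bibitem[GGT89]{GGT89}
G.~Gallo, M.~D. Grigoriadis, and R.~E. Tarjan.
A fast parametric maximum flow algorithm and applications.
\emph{SIAM Journal on Computing} 18(1), 1989.

\bibitem[GKK13]{GKK13}
A.~Goel, M.~Kapralov, and S.~Khanna.
Perfect matchings in $O(n\log n)$ time in regular bipartite graphs.
\emph{SIAM Journal on Computing} 42(3), 2013.

\bibitem[GKKV95]{GKKV95}
E.~F. Grove, M.-Y. Kao, P.~Krishnan, and J.~S. Vitter.
Online perfect matching and mobile computing.
WADS 1995.

\bibitem[HKN14]{HKN14}
M.~Henzinger, S.~Krinninger, and D.~Nanongkai.
Sublinear-time decremental algorithms for single-source reachability and shortest paths on directed graphs.
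STOC 2014. arXiv:1504.07959.

\bibitem[HKN15]{HKN15}
M.~Henzinger, S.~Krinninger, and D.~Nanongkai.
Improved algorithms for decremental single-source reachability on directed graphs.
ICALP 2015.

\bibitem[HKNS15]{HKNS15}
M.~Henzinger, S.~Krinninger, D.~Nanongkai, and T.~Saranurak.
Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture.
STOC 2015. arXiv:1511.06773.

\bibitem[Liu25]{Liu25}
Y.~P. Liu.
Incremental shortest paths in almost linear time via a modified interior point method.
arXiv:2506.19207, 2025.

\end{thebibliography}

\end{document}
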